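\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\M}{{\overline{\mathcal M}}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\pt}{{\rm pt}}
\newcommand{\stmt}[2]{\medskip\noindent{\sc #1} #2:}
\newcommand{\pf}{\medskip\noindent{\it Proof}: }
\newcommand{\done}{\hfill$\Box$\medskip}
\begin{document}

\title{Generalized cohomology of Hamiltonian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that a Hamiltonian fibration with closed fiber splits additively in complex cobordism, and hence in integral cohomology, if its base has torsion-free homology or is a stably rational projective manifold. The second case answers a question of Bai, Pomerleano and Xu. The first extends the Blanchard--Deligne degeneration theorem to integer coefficients, over every simply-connected projective manifold with torsion-free cohomology.\end{abstract}

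\maketitle

\section*{Introduction}

This paper shows that, over a large class of bases, no complex-oriented cohomology theory can distinguish a Hamiltonian fibration additively from a product. The fiber is an arbitrary closed symplectic manifold.

\medskip\noindent{\sc Theorem}: Let $M \to P \to B$ be a Hamiltonian fibration over a connected finite complex, and let $R$ be a subring of $\Q$. Suppose that either

(a) $H_i(B;R)$ is torsion-free for all $i \geq 2$, or

(b) $B$ is a stably rational smooth complex projective variety.

\noindent Then $P$ is split over $MU_R = MU \otimes R$, in the sense of \S 1.1. In particular
$$MU_R \wedge P_+ \simeq MU_R \wedge (B \times M)_+ \;.$$

For $R = \Z$ this gives $h^*(P) \cong h^*(B \times M)$ in every complex-oriented theory $h$, and the Leray--Serre spectral sequence degenerates with arbitrary constant coefficients. This applies, for example, to any smooth projective family over a K3 surface, or over a smooth complete intersection of dimension at least two. Some hypothesis on $B$ is necessary (\S 3.1).

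The argument starts from an idea of Morava \cite{Mo}. He proposed to read the space of stable maps as a complex-oriented correspondence, so that a Gromov--Witten invariant becomes a map of module spectra attached to a \emph{family} of curves. In \S 2.1 we use such a map to prove that the local system of spectra formed by the fibers of $P$ is constant along every family of nodal rational curves. Part (b) follows quickly (\S 2.2). The main step toward (a) is in \S 2.3: this constancy survives when a cell is attached to the base along a Hopf map $S^{2c-1} \to \CP^{c-1}$, although the fibration itself need not extend over the cell. After all such cells have been attached, maps from products of projective spaces are unobstructed (\S 2.4). The Ravenel--Wilson calculation of the homology of the spaces in the $\Omega$-spectrum for $MU$ then lets us pass from those products to all torsion-free complexes (\S 2.5).

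Rational degeneration for smooth projective morphisms is due to Blanchard and Deligne \cite{Bl,De}. For Hamiltonian fibrations over $S^2$ it was proved by Lalonde, McDuff and Polterovich \cite{LMP,Mc}, using Seidel's representation \cite{Se}. Lalonde and McDuff \cite{LM} asked whether it holds over every base, and many cases are treated in \cite{Ha,Hy,Ke,LM}. That statement is the case $R = \Q$ of (a); our subject here is torsion. Abouzaid, McLean and Smith \cite{AMS} proved splitting in complex-oriented theories over $S^2$ (see also \cite{BX}), and Bai and Pomerleano \cite{BP} extended this to products of Grassmannians. The closest earlier work is that of Bai, Pomerleano and Xu \cite{BPX}. They prove splitting with \emph{field} coefficients over stably rational bases, and over monotone bases having a Gromov--Witten invariant with two point insertions which is nonzero in the field. In \cite[\S 1.2]{BPX} they ask for the complex-oriented statement over stably rational bases, which is (b). These results with torsion coefficients rest on holomorphic spheres in the base; part (a) requires none.

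Two appendices contain technical material. The first recalls the construction of transfers along orbifolds, following \cite{AMS,Ch}. The second proves the approximation lemma on which \S 2.3 depends.

\section{Notation and conventions}

\subsection{} Let $(M,\omega)$ be a closed connected symplectic manifold. A Hamiltonian fibration is a bundle with fiber $M$ and structure group $\Ham(M)$. This group is connected, so $B\Ham(M)$ is simply-connected; we replace it by a CW model. Over a manifold such a bundle may be taken smooth \cite[\S 2.1]{LM}.

We call $P \to B$ \emph{split} over a ring spectrum $h$ if the unit map $M_+ \to h \wedge M_+$ of a fiber extends to a stable map $P_+ \to h \wedge M_+$. Together with the projection to $B$, an extension defines a map
$$h \wedge P_+ \to h \wedge (B \times M)_+$$
which respects the skeletal filtration of $B$, and is an equivalence by induction over cells. Splitting is inherited along ring maps, such as $MU \to H\Z$.

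\subsection{} Until \S 2.6 we fix a prime $p$ and a Morava $E$-theory $E$ of height $n \geq 1$. Thus $E$ is a complex-oriented $K(n)$-local commutative ring spectrum, $E_* = E_0[u^{\pm 1}]$, and $E_0$ is a complete Noetherian local ring with finite residue field. Put $V = E \wedge M_+$.

A \emph{local system} on $X$ will mean a map $F : X \to B\Aut_E(V)$, that is, a bundle of $E$-module spectra with fiber $V$. Homotopic maps are called equivalent, and a null-homotopic one is called trivial. Over a connected base, a morphism of local systems which is an equivalence on one fiber is an equivalence. A Hamiltonian fibration defines the local system $x \mapsto E \wedge (P_x)_+$. We write $F_M$ for the universal example, on $B\Ham(M)$. If its pullback to $B$ is trivial, then $P$ is split over $E$.

\stmt{Lemma}{1.2} (a) Two local systems on a connected countable CW complex are equivalent if they are equivalent on each finite subcomplex.

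(b) Let $X' \to X$ be a map of finite complexes with torsion-free $\Z_{(p)}$-homology, which is onto on this homology. If $X$ is simply-connected, a local system on $X$ which becomes trivial on $X'$ is trivial.

\pf (a) Exhaust the complex by connected finite subcomplexes $X_i$. The homotopy classes of morphisms over $X_i$ form a finitely generated $E_0$-module, which is compact. By Nakayama's lemma, whether a morphism is an equivalence depends only on its class modulo the maximal ideal. The equivalences thus form an inverse system of nonempty compact sets. Its limit is nonempty, and the Milnor sequence lifts an element of the limit to a morphism over the whole complex.

(b) This is the usual comparison argument, as in \cite{LM}. Consider the Atiyah--Hirzebruch spectral sequence for sections of $\Hom_E(V,F)$. Its $E_2$-term over $X$ injects into its $E_2$-term over $X'$. The second spectral sequence collapses: it is generated by constant sections, as a module over the collapsing spectral sequence for $MU_{(p)}^*(X')$. So the first collapses too, and the identity of a fiber extends to a morphism $V \to F$. \done

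\subsection{} Let $\cH \subset \M_{0,1}(\CP^N,d)$ be the open set of one-pointed stable maps which are closed embeddings. It is a smooth variety, and so is its universal curve $\cC \subset \cH \times \CP^N$. A \emph{family of rational curves} $\pi : C \to Y$ is the pullback of $\cC$ along a continuous map from $Y$ to some $\cH$. The marked point defines a section $\sigma : Y \to C$.

We call the family \emph{analytic} if $Y$ is a Stein complexification \cite{Gra} of a closed connected real-analytic manifold $Y_\R$, the classifying map is holomorphic, and its restriction to $Y_\R$ is transverse to $\cC \to \cH$. We shrink $Y$ about $Y_\R$ whenever convenient. Then $C$ is a K\"ahler manifold, $C_\R = \pi^{-1}Y_\R$ is a closed manifold, and the general fiber is smooth.

\stmt{Lemma}{1.3} A family over a connected finite polyhedron $Y_0$, together with a map $f$ from its total space to a CW complex $Z$, is pulled back along a map $Y_0 \to Y_\R$ from an analytic family with a map to $Z$.

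\pf Embed $Y_0$ in $\R^a$, and let $\Gamma \subset \R^a \times \cH$ be the graph of the classifying map. The map $f$ extends to the curves lying over an open neighborhood of $\Gamma$. Inside this choose a smaller neighborhood which is a compact connected manifold with boundary, and let $Y_\R$ be its double. Approximate the folding map $Y_\R \to \R^a \times \cH$ by a real-analytic map with the required transversality. A close approximation still carries an open set diffeomorphically onto a neighborhood of $\Gamma$, so $\Gamma$ lifts to $Y_\R$. Now complexify. \done

\subsection{} A \emph{chart} over a manifold $X$ consists of
\begin{itemize}
\item a compact Lie group $G$, acting with finite stabilizers on a manifold $\cT$;
\item a $G$-vector bundle $\cE \to \cT$, with a continuous equivariant section $\fs$;
\item an invariant map $e : \cT \to X$, proper on $\fs^{-1}(0)$;
\item a stable complex structure on the virtual $G$-bundle $T\cT - \fg - \cE - e^*TX$, which is to have rank zero.
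\end{itemize}
We call it \emph{birational} if there is a nonempty open $X_1 \subset X$ over which $\fs$ is topologically transverse to zero and $\fs^{-1}(0)$ is a principal $G$-bundle. The following lemma is proved in Appendix I.

\stmt{Lemma}{1.4} Given a birational chart and a local system $H$ on $X$, a section $a$ of $e^*H$ over the Borel construction $\cT_{hG}$ has a transfer $e_!a$, which is a section of $H$ over any prescribed compact subset of $X$. Over $X_1$ it is the product of $a$ with a unit in $E$-cohomology. The same holds with $H = \Hom_E(F_1,F_2)$.\medskip

For example, let $X' \to X$ be a proper bimeromorphic map from an effective complex orbifold to a connected complex manifold. The frame bundle $\cT$ of $X'$ is a birational chart with $\cE = 0$; write $X'_h = \cT_{hG}$. The transfer of an equivalence is an equivalence at a general point, and hence everywhere. So \emph{two local systems on $X$ which are equivalent on $X'_h$ are equivalent on $X$}.

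\section{Local systems which are constant on rational curves}

\subsection{} Call a local system $F$ on $Z$ \emph{invariant} if
$$f^*F \simeq \pi^*\sigma^*f^*F$$
for every family of rational curves $\pi : C \to Y$ over a finite polyhedron, and every map $f : C \to Z$. No compatibility between these equivalences is required. Pullbacks of invariant systems are invariant.

We use the following form of the construction of global Kuranishi charts in \cite[\S\S 4, 6]{AMS}; see also \cite{AMS2,HS}. \emph{A compact set of marked genus zero stable maps, to an almost complex manifold tamed by a symplectic form, has a neighborhood in its moduli space of the form $\fs^{-1}(0)/G$, with $G,\cT,\cE,\fs$ as in \S 1.4. The evaluation maps extend to $\cT$, the virtual bundle $T\cT - \fg - \cE$ is stably complex of the expected rank, and $\fs$ is topologically transverse to zero at regular curves.} [In these references the target is closed, and the compact set is the whole moduli space. Closedness serves to make that space compact, so that a single choice of auxiliary data achieves transversality along it. The construction takes place near the given curves, and applies unchanged to a compact set of curves in an open target. We make no use of the uniqueness of charts.]

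\stmt{Proposition}{2.1} The local system $F_M$ on $B\Ham(M)$ is invariant.

\pf We first arrange that $f$ kills the homology class of the curves, by a version of the doubling used in \cite{LMP,AMS}. Let $\bar C$ be the complex conjugate family, with section $\bar\sigma$. Replace $C_y$ by the curve
$$(C_y \times \bar\sigma \times 0) \cup (\sigma \times \bar\sigma \times \CP^1) \cup (\sigma \times \bar C_y \times \infty) \subset \CP^N \times \CP^N \times \CP^1 ,$$
marked at $(\sigma,\bar\sigma,1)$. Map it by $f$ on the two outer pieces, and by a constant on the middle one. The assertion for the new family implies the assertion for the old one, by restriction.

By Lemma 1.3 we may now suppose the family analytic. Let $P \to C$ be the Hamiltonian fibration classified by $f$. Since $B\Ham(M)$ is simply-connected, $f$ is null-homotopic on a smooth fiber. Hence there is a ball $Y_1 \subset Y$ over which $P = Y_1 \times \CP^1 \times M$.

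Choose a Hamiltonian connection on $P$, with coupling form $\kappa$, and compatible almost complex structures on the fibers; take both to be products over $Y_1$. They define an almost complex structure on $P$ for which $P \to C$ is holomorphic. After shrinking $Y$, it is tamed by the sum of $\kappa$ and a large multiple of the K\"ahler form of $C$.

Let $\M$ be the space of genus zero stable maps to $P$, with two marked points, such that
\begin{itemize}
\item the degree in $\CP^N$ is that of a fiber of $\pi$;
\item the integral of $\kappa$ is $0$, and that of $c_1(TP)$ is $2$;
\item the first marked point lies over $\sigma(Y)$.
\end{itemize}
Since $Y$ is Stein, each of these curves lies over a single point of $Y$. Their energy is fixed, so $\M \to Y$ is proper by Gromov compactness. The expected dimension of $\M$ is $\dim P$. Over $Y_1$ the curves are the constant sections $y \times \CP^1 \times m$. These are regular and have no automorphisms, and $\ev_2 : \M \to P$ is a homeomorphism over $P|_{Y_1}$.

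Shrink $Y$ once more, and apply the construction quoted above. Impose the condition on the first marked point by adding the normal line of $\sigma(Y) \subset C$ to $\cE$. Near the zero set, $(\ev_1,\ev_2)$ takes values in a tubular neighborhood of the submanifold $\sigma^*P \times_Y P$ of $P \times P$; after composing with the retraction, we may assume that it takes values in this submanifold. We obtain a birational chart over $P$, with $e = \ev_2$.

Let $H$ be the pullback of $\pi^*\sigma^*f^*F_M$ to $P$. Its fiber at a point over $y$ is $E \wedge (P_{\sigma(y)})_+$. Thus $\ev_1$ defines a section $a$ of $e^*H$. The transfer $e_!a$ is a section of $H$ over $P|_{Y_\R}$, which is the same thing as a morphism
$$f^*F_M \to \pi^*\sigma^*f^*F_M$$
over $C_\R$. Above a point of $Y_1 \cap Y_\R$, which we may suppose nonempty, this is the endomorphism of $E \wedge M_+$ given by cap product with a unit of $E^0(M)$. It is therefore an equivalence. \done

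No further symplectic geometry will be needed.

\subsection{} Invariance has a birational reformulation. Let $Y$ be a connected complex manifold. Let $X \subset Y \times \CP^N$ be an irreducible closed analytic set, which is a smooth $\CP^1$-bundle off a proper analytic subset of $Y$. Let $S \subset X$ be an irreducible analytic set mapping bimeromorphically to $Y$, and let $b : X \to \bar X$ be a proper bimeromorphic map to a complex manifold.

\stmt{Proposition}{2.2} Let $F_1,F_2$ be local systems on $\bar X$. Suppose that $b^*F_1$ is invariant, that $b^*F_2$ is pulled back from $Y$, and that the two are equivalent on $S$. Then $F_1 \simeq F_2$.

\pf By Lemma 1.2(a) we may work over relatively compact sets. The general fibers of $(X,S)$ define a meromorphic map from $Y$ to the stack $\M_{0,1}(\CP^N,d)$. Let $Y'$ be a resolution of the closure of its graph. It exists as a complex orbifold, since canonical resolution commutes with local isomorphisms \cite{BM}. Let $\pi' : C' \to Y'$ be the induced curve, with section $\sigma'$. The map $C' \to X$ is proper and bimeromorphic, and carries $\sigma'$ into $S$.

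Over a finite subcomplex of $Y'_h$ this is a family in the sense of \S 1.3. Indeed, the fiberwise sections of a relatively very ample line bundle form a vector bundle, which is a quotient of a trivial one. Hence
$$F_1 \simeq \pi'^*\sigma'^*F_1 \simeq \pi'^*\sigma'^*F_2 \simeq F_2$$
over each compact part of the Borel construction of $C'$. Pull back to a resolution $C''$ of $C'$, and apply Lemma 1.2(a) and \S 1.4 to $C'' \to \bar X$. \done

\noindent{\sc Corollary} 2.2: (a) If $W$ is a finite complex, an invariant system on $W \times \CP^j$ is the pullback of its restriction to $W \times \pt$.

(b) An invariant system on a stably rational projective manifold $B$ is trivial.

\pf (a) We may take $W$ connected, and replace it by a homotopy equivalent open subset of some $\C^a$. Let $X$ be the blowup of $\bar X = W \times \CP^j$ along $W \times \pt$. It is a $\CP^1$-bundle over $Y = W \times \CP^{j-1}$, and we take $S$ to be the exceptional divisor.

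(b) Choose a birational map $\varphi$ from $\CP^m$ to $\bar X = B \times \CP^r$, and a point $o$ at which it is regular. Let $Y$ be the space of lines through $o$, and let $X \subset Y \times \CP^m \times \bar X$ be the closure of the set of triples $(\ell,x,\varphi(x))$ with $x \in \ell$. A general line through $o$ misses the indeterminacy locus. The section $x = o$ maps to a single point of $\bar X$, so we may take $F_2$ trivial. Thus the system is trivial on $B \times \CP^r$, and hence on $B$. \done

\subsection{} Let $W$ be a finite complex, let $c \geq 2$, and let $g : W \times \CP^{c-1} \to Z$ be a map. Composing $g$ with the Hopf map, form
$$Z^+ = Z \cup_{W \times S^{2c-1}} (W \times D^{2c}) \;,$$
where $D^{2c}$ is the unit ball of $\C^c$. Then $g$ extends to a map $W \times \CP^c \to Z^+$.

\stmt{Proposition}{2.3} An invariant system $F$ on $Z$ extends to an invariant system $F^+$ on $Z^+$.

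\pf By Corollary 2.2(a), $F \circ g$ is homotopic to a map which factors through $W$. Define $F^+$ by running such a homotopy along the radii of $D^{2c}$.

Let $\beta : \tilde Z \to Z^+$ be obtained by blowing up the center of $D^{2c}$. The blown-up ball is the mapping cylinder of the Hopf map, so $g$ defines a retraction $\rho : \tilde Z \to Z$. On the attached piece both $F^+ \circ \beta$ and $F \circ \rho$ factor through $W \times \CP^{c-1} \times [0,1]$, and they agree at the outer end. Hence $\beta^*F^+ \simeq \rho^*F$, and so $\beta^*F^+$ is invariant.

Now consider a family $\pi : C \to Y$, which we may take to be analytic, and a map $f : C \to Z^+$. On the preimage $U$ of $W \times {\rm int}\,D^{2c}$ write $f = (w,s)$. Extend $s$ from the closed set $\{|s| \leq 2/3\} \subset U$ to a continuous function $C \to \C^c$. By the lemma of Appendix II, after shrinking $Y$ this function can be approximated within $1/6$ by a function $s'$ which is a holomorphic submersion near its zeros. Replace $s$ by $s'$ where $|s| \leq 1/2$, and interpolate linearly where $1/2 \leq |s| \leq 2/3$.

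This changes $f$ by a homotopy. Afterwards $K = f^{-1}(W \times 0)$ is a closed complex submanifold of $C$ of codimension $c$, cut out holomorphically by $s$. So if $b : X \to C$ is the blowup along $K$, then $f \circ b$ lifts to $\tilde Z$. It follows that $b^*f^*F^+$ is invariant.

After shrinking the Stein manifold $Y$, we can embed $X$ in some $Y \times \CP^{N'}$. Since $c \geq 2$, the general fiber of $\pi$ misses $K$. Proposition 2.2 now applies, with $\bar X = C$, with $S$ the strict transform of $\sigma(Y)$, and with
$$F_1 = f^*F^+ \;, \qquad F_2 = \pi^*\sigma^*f^*F^+ \;.$$
Its conclusion is the required equivalence. \done

\subsection{} Let $Z$ be simply-connected, with an invariant system $F$. Make the attachment of \S 2.3 for every finite $W$, every $c \geq 2$, and every homotopy class of maps $g$. Repeat this countably often, and call the union $Z^\sharp$. It is simply-connected. A compact subset involves only finitely many attachments, so $F$ extends to an invariant system $F^\sharp$ on $Z^\sharp$.

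Call a finite CW pair $(X,X_0)$ \emph{soft} if, for every finite $W$, each map $X_0 \to \Map(W,Z^\sharp)$ extends over $X$. The pairs $(S^k,\pt)$ are soft, and by construction so are the pairs $(\CP^c,\CP^{c-1})$. By a \emph{standard complex} we mean a finite product of spaces $\CP^a$ and reduced suspensions $\Sigma\CP^a$, with the product cell structure.

\stmt{Proposition}{2.4} Let $A$ be a standard complex. Every map from a skeleton of $A$ to $Z^\sharp$ extends over $A$, and the pullback of $F^\sharp$ along any map $A \to Z^\sharp$ is trivial.

\pf Write $Z' = \Map(W,Z^\sharp)$, with an arbitrary base point. We prove three facts about softness.

(i) \emph{The pair $(\Sigma\CP^a,\Sigma\CP^{a-1})$ is soft.} A based map $\CP^{a-1} \to \Omega Z'$ extends to a map from $\CP^a$ to the free loopspace of $Z'$. Evaluating the extension at the base point of the circle gives an element of $\pi_{2a}Z'$. Evaluation has a section, so this element can be cancelled by altering the extension on the top cell. The altered map deforms into $\Omega Z'$, relative to $\CP^{a-1}$.

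(ii) \emph{The pair $(S^k \times S^l, S^k \vee S^l)$ is soft for $k,l \geq 2$.} We must show that Whitehead products vanish in $Z'$. Each $x \in \pi_2Z'$ extends over $\CP^2$, so $x \circ \eta = 0$. The formula
$$(x+y) \circ \eta = x \circ \eta + y \circ \eta + [x,y]$$
then settles the case $k = l = 2$, for every $W$. In general put $W' = S^{k-2} \times S^{l-2}$. Classes $x \in \pi_kZ'$ and $y \in \pi_lZ'$ define classes in $\pi_2\Map(W',Z')$, based at the constant map, and their Whitehead product vanishes. Up to sign, it is adjoint to the composite of $[x,y]$ with the collapse $S^3 \wedge W'_+ \to S^{k+l-1}$. This collapse has a homotopy section, so $[x,y] = 0$.

(iii) \emph{If $X = X_0 \cup e^k$ and $X' = X'_0 \cup e^l$ are soft pairs with $k,l \geq 2$, then their product is soft.} Suppose given a map $g$ from $X_0 \times X' \cup X \times X'_0$ to $Z'$. Consider the fibration over $X'$ whose fiber at $x'$ is the space of extensions of $g(-,x')$ from $X_0$ to $X$. We have a section over $X'_0$, and must extend it. Since $(X,X_0)$ is soft, the fibration has some section over all of $X'$. That section identifies it, up to fiber homotopy equivalence, with the bundle of spaces $\Omega^k(Z',g(x_0,x'))$, where $x_0$ is a point on the boundary of $e^k$. So it suffices to know that $(S^k,\pt) \times (X',X'_0)$ is soft. The same argument with the factors exchanged reduces this to (ii).

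By (i) and (iii), the closure of each positive-dimensional cell of $A$ forms a soft pair with its boundary. This proves the first assertion.

For the second, replace each factor $\Sigma\CP^a$ by $S^1 \times \CP^a$. We get a map $A' \to A$, onto in homology, where $A'$ is the product of a torus with some projective spaces. By Corollary 2.2(a), the system on $A'$ is pulled back from the torus. The torus maps to the base point of $A$, so the system is trivial on $A'$. Lemma 1.2(b) finishes the proof. \done

\subsection{} Write $\underline{MU}_k = \Omega^\infty\Sigma^kMU$. For $k \geq 2$ this space is simply-connected and of finite type, and Wilson \cite{Wi} proved that its homology is torsion-free. Ravenel and Wilson \cite[\S\S 4--5]{RW} proved that its homology is generated, under the Pontryagin product, by the images of the maps
$$S^\epsilon \wedge \CP^\infty \wedge \dots \wedge \CP^\infty \to \underline{MU}_k \qquad (\epsilon = 0,1)$$
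which represent the classes $\Sigma^\epsilon(\alpha x_1 \cdots x_l)$. Here $\alpha \in MU^*(\pt)$, the $x_i$ are the orientation classes, and $l \geq 1$ for reasons of degree. Consequently, if $Q$ is a finite product of spaces $\underline{MU}_k$ with $k \geq 2$, then \emph{$H_*(Q;\Z)$ is free, and is spanned by the images of standard complexes}.

\stmt{Proposition}{2.5} An invariant system on a simply-connected space $Z$ becomes trivial under any map $f : B \to Z$ from a finite complex with torsion-free integral homology.

\pf Regard $f$ as a map to $Z^\sharp$. Let $Z_j$ be the $j$th Postnikov section of $Z^\sharp$, and put $\pi_j = \pi_jZ^\sharp$. We claim that $B \to Z_j$ factors up to homotopy through a space $Q$ as above. For $j = 1$ take a point.

Suppose given a factorization $B \to Q \to Z_{j-1}$. Any map from a standard complex $A$ to $Z_{j-1}$ lifts to $Z^\sharp$. Indeed, it lifts on the $j$-skeleton, that lift extends over $A$ by Proposition 2.4, and two maps to $Z_{j-1}$ which agree on the $j$-skeleton are homotopic. So the pullback of the $k$-invariant to
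$$H^{j+1}(Q;\pi_j) = \Hom(H_{j+1}Q,\pi_j)$$
vanishes on a spanning set, and is zero. Choose a lift $Q \to Z_j$.

The two resulting maps $B \to Z_j$ differ by the action of a class in
$$H^j(B;\pi_j) = H^j(B;\Z) \otimes \pi_j \;,$$
say $\sum_{i=1}^m y_i \otimes \alpha_i$. Since $B$ is torsion-free, each $y_i$ lifts to $MU^j(B)$. The given map $B \to Z_j$ therefore factors through
$$Q \times (\underline{MU}_j)^m \to Z_j \times K(\pi_j,j) \to Z_j \;,$$
and the claim follows.

Now take $j \geq \dim B$. Give $Q$ a cell structure with zero cellular differential, and let $Q'$ be its $j$-skeleton. The map $B \to Q$ deforms into $Q'$, and $Q' \to Z_j$ lifts to $Z^\sharp$. The composite $B \to Q' \to Z^\sharp$ is homotopic to $f$. The homology of $Q'$ is spanned by the images of finitely many $j$-skeleta of standard complexes. On these $F^\sharp$ is trivial, by Proposition 2.4. By Lemma 1.2(b) it is trivial on $Q'$, and hence on $B$. \done

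\subsection{} We can now prove the theorem. We show first that $P$ is split over $E$, at every height: for all $p$ in case (b), and in case (a) for all $p$ such that $H_i(B;\Z_{(p)})$ is torsion-free for $i \geq 2$.

In case (b) this follows from Proposition 2.1 and Corollary 2.2(b). In case (a) the classifying map factors through the quotient of $B$ by its one-skeleton. So we may assume that $B$ is simply-connected, with torsion-free $\Z_{(p)}$-homology. There is then a $p$-local equivalence $B' \to B$ from a finite complex with torsion-free integral homology. [Suppose that the $k$-skeleton $B'_k$ has been built, inducing an isomorphism on $\Z_{(p)}$-homology through degree $k$. By the Hurewicz theorem $\pi_{k+1}(B,B'_k) \otimes \Z_{(p)} = H_{k+1}(B;\Z_{(p)})$. Attach cells along integral classes which form a basis. Their boundaries in the free group $H_k(B'_k;\Z)$ vanish after localization, and hence vanish.] Propositions 2.1 and 2.5 make $F_M$ trivial on $B'$, and Lemma 1.2(b) makes it trivial on $B$.

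The passage from high chromatic height to cobordism follows the strategy of \cite{AMS}. The stable boundary map $\Sigma^{-1}(P/M) \to M_+$ corresponds by duality to a class $\delta \in \pi_0X$, where $X$ is a finite spectrum. The fibration is split over $h$ exactly when $\delta$ maps to zero in $h_0(X)$.

By Landweber's theorems \cite{La}, $BP_*(X)$ has a finite filtration by subcomodules, whose quotients are shifts of modules $BP_*/(p,v_1,\dots,v_{k-1})$ with $k \geq 0$. Moreover $E_* \otimes_{BP_*} -$ is exact on comodules, and carries $BP_*(X)$ to $E_*(X)$. In any fixed degree, each of these quotients injects into its tensor product with $E_*$ once the height is large. So $BP_0(X) \to E_0(X)$ is injective for large height. Hence $\delta$ vanishes in $BP_0(X)$, and therefore in $MU_0(X) \otimes \Z_{(p)}$.

This holds for every prime which is not invertible in $R$, and also for all sufficiently large primes. Thus $\delta$ vanishes in $MU_0(X) \otimes R$, and the theorem is proved. \done

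\noindent{\sc Corollary} 2.6: Let $P \to B$ be a smooth morphism of complex projective manifolds, with connected fiber $M$ and simply-connected base. If $H^*(B;\Z)$ is torsion-free, then $H^*(P;\Z) \cong H^*(B \times M;\Z)$ additively, and the integral Leray spectral sequence degenerates at $E_2$. If $H^*(B;\Z)$ merely has no $p$-torsion, the same holds with coefficients in $\Z_{(p)}$ or $\Z/p^k$.

\pf A K\"ahler form on $P$ makes it a symplectic fibration whose fiberwise symplectic class extends to the total space. Over a simply-connected base, such a fibration is Hamiltonian \cite[\S 2.1]{LM}. \done

\section{Some questions}

\subsection{} Torsion in the base can obstruct splitting. A generator of $\pi_2BPU(p) = \Z/p$ extends over $S^2 \cup_p e^3$, and so defines a Hamiltonian fibration with fiber $\CP^{p-1}$. Its hyperplane class transgresses to a nonzero element of $H^3(S^2 \cup_p e^3;\Z)$. An example over a Fano manifold is given in \cite[\S 6]{BPX}. On the other hand a rational variety may have torsion, as the blowup of a projective space along an Enriques surface does. Which finite complexes have the property that all Hamiltonian fibrations over them split over $MU$?

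\subsection{} The splittings constructed here depend on many choices, and we make no claim about products. The proof of Corollary 2.6 also leaves algebraic geometry altogether, since $Z^\sharp$ has no evident algebraic meaning. Is there a version of that corollary for \'etale cohomology with torsion coefficients, in positive characteristic?

\section*{Appendix I : transfers along orbifolds}

We prove Lemma 1.4. It is a form, with local coefficients, of the duality for orbifolds due to Cheng \cite{Ch} and used in \cite{AMS}.

Enlarge the prescribed compact set to a compact submanifold $X_0 \subset X$ of codimension zero. Let $\cT_0 \subset \cT$ be a compact invariant submanifold of codimension zero, whose interior contains the zeros of $\fs$ over $X_0$. Let $D$ be the spectrum of sections of $e^*H$ over $\cT_0$. The group $G$ acts on $D$, and $a$ defines an element of $\pi_0D^{hG}$.

Embed $\cT_0$ equivariantly in a unitary representation $L$, and hence, using $e$, in $X \times L$. Multiply a section by the pullback under $\fs$ of the Thom class of $\cE$, and apply the Pontryagin--Thom collapse. Since $T\cT - \fg - \cE - e^*TX$ is stably complex, it is $E$-oriented on the Borel construction. The result is thus a $G$-invariant map
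$$S^\fg \wedge D \to \Gamma(X_0;H) \;,$$
which factors through $(S^\fg \wedge D)_{hG}$.

There is also a natural norm map $(S^\fg \wedge D)_{hG} \to D^{hG}$ \cite{Kl}. It is a $K(n)$-equivalence. Indeed, $\cT_0$ is built from finitely many equivariant cells with finite isotropy. This reduces the assertion to the case of a finite group acting on a $K(n)$-local spectrum, where it is the vanishing theorem for Tate cohomology \cite{GS,HoS}. Both $D^{hG}$ and $\Gamma(X_0;H)$ are $K(n)$-local, so we may invert the norm to obtain
$$e_! : D^{hG} \to \Gamma(X_0;H) \;.$$

The construction commutes with shrinking $X_0$ and $\cT_0$, and it satisfies the projection formula $e_!(e^*\bar a) = e_!(1)\,\bar a$. Over $X_1$, the section $a$ is of the form $e^*\bar a$ near the zero set. At a point of $X_1$ the class $e_!(1)$ is the local degree of $(e,\fs)$ on $\cT/G$, which is $\pm 1$. So $e_!(1)$ is a unit over $X_1$. \done

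\section*{Appendix II : making a zero set holomorphic}

\noindent{\sc Lemma}: Let $\pi : C \to Y$ be an analytic family of rational curves, and let $c \geq 2$. After shrinking $Y$ about $Y_\R$, any continuous $s : C \to \C^c$ can be approximated uniformly, to any given accuracy, by a continuous function which is a holomorphic submersion near its zero set.\medskip

We first make $s$ holomorphic along the fibers near its zeros, one order of vanishing at a time, as is customary for maps with prescribed singularities. The tool is Gromov's convex integration theorem \cite{Gro}, \cite[\S 18.4]{EM}: a formal solution of an open ample first-order relation is homotopic, through formal solutions, to a $C^0$-close genuine solution, relative to any closed set near which it is already genuine. We then make $s$ holomorphic in all variables.

\subsection*{II.1} Let $\cN \subset C_\R$ be the set of nodes of fibers. It is a compact totally real submanifold of $C$. On $C_\R - \cN$ let $\xi$ be the vertical tangent line, and let $J^m$ be the bundle of $m$-jets of holomorphic $\C^c$-valued functions along the fibers. The kernel of $J^m \to J^{m-1}$ is $\Hom(\xi^{\otimes m},\C^c)$. Fix $\mu$ with $2c(\mu+1) > \dim C_\R$.

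For a smooth section $\tau$ of $J^\mu$, and $1 \leq m \leq \mu+1$, write $\tau_m$ for its image in $J^{m-1}$, and $\Sigma_m$ for the zero set of $\tau_m$. Thus $\tau_1$ is a function. Call $\tau$ \emph{generic} if every $\tau_m$ is transverse to zero; then $\Sigma_{\mu+1}$ is empty. Call it \emph{holonomic} on an open set if there $\tau_1$ is holomorphic along the fibers and $\tau = j^\mu\tau_1$.

Approximate $s|_\cN$ by a function $h_0$ which is holomorphic on a Stein neighborhood of $\cN$ in $C$. Finitely many holomorphic functions generate all $\mu$-jets near $\cN$, so by Sard's theorem we may assume that $j^\mu h_0$ is generic. Extend it, from a smaller neighborhood of $\cN$, to a generic $\tau$ with $\tau_1$ close to $s$. This starts a downward induction on $m$, whose step is the following.

\medskip\noindent\emph{Suppose that $\tau$ is generic, and holonomic near the compact set $\cN \cup \Sigma_{m+1}$. Then it can be changed, away from that set and with an arbitrarily small change in $\tau_1$, to a generic section which is holonomic near $\cN \cup \Sigma_m$.}

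\subsection*{II.2} On $\Sigma_m - \Sigma_{m+1}$ the section $\tau_{m+1}$ is a nonzero element of $\Hom(\xi^{\otimes m},\C^c)$. It thus defines a complex-linear injection
$$\iota : \xi \to \Hom(\xi^{\otimes(m-1)},\C^c) \subset J^{m-1} \;.$$
Where $\tau$ is holonomic, $\iota$ is the derivative of $\tau_m$ along $\xi$. Our first task is to make this true everywhere.

Choose neighborhoods $O_1 \Subset O_2 \Subset O$ of $\cN \cup \Sigma_{m+1}$, with $\tau$ holonomic on $O$. Extend $\iota$, as an injection of the same form, over a thin compact neighborhood $T$ of $\Sigma_m - O_1$. Choose a connection $\nabla$ on $J^{m-1}$, and consider the condition that $\nabla v|_\xi$ be injective, for a section $v$ of $J^{m-1}$. This relation is open. It is ample because $J^{m-1}$ has real rank at least four: its intersection with a principal subspace is empty, or everything, or the complement of a real line.

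Interpolating between $\nabla\tau_m|_\xi$ near $\bar O_2$ and $\iota$ outside $O$ gives a formal solution on $T$. By Gromov's theorem there is a genuine solution, $C^0$-close to $\tau_m$ and equal to it on $T \cap \bar O_2$. Cut the change off near $\partial T - O_2$, where $\tau_m$ does not vanish, and make the result transverse to zero. Call the new section $\tau_m$ again, and call its zero set $\Sigma$.

Along $\Sigma - \Sigma_{m+1}$ the vertical derivative of $\tau_m$ is now homotopic to $\iota$ through real-linear injections, relative to $\Sigma \cap \bar O_2$. Cover this homotopy by a path of real automorphisms of $J^{m-1}|_\Sigma$ which starts at the identity. Apply these to $\tau_m$ in a thin tubular neighborhood of $\Sigma$, with a cutoff function as the path parameter. This does not alter the zero set, and it is a $C^0$-small change. So we may assume that
$$d\tau_m|_\xi = \iota \quad \mbox{ along } \Sigma - \Sigma_{m+1} \;.$$

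In particular $\xi \cap T\Sigma = 0$ there. Near the compact set $\Sigma - O_1$ we can therefore find a submanifold $S \supset \Sigma$ of codimension two, transverse to $\xi$. A neighborhood is fibered over $S$ by discs lying in the curves. Choose a holomorphic function $h_x$ on the disc through $x$, depending smoothly on $x \in S$, such that
\begin{itemize}
\item the $(m-1)$-jet of $h_x$ at $x$ is $\tau_m(x)$;
\item for $x \in \Sigma$, its $m$-jet is the one given by $\iota(x)$;
\item $h_x = \tau_1$ for $x$ near $\bar O_1$.
\end{itemize}
These conditions are affine and locally solvable, so a partition of unity on $S$ gives a solution $h$.

The sections $j^{m-1}h$ and $\tau_m$ agree on $S$, and have the same derivative along $\xi$ at points of $\Sigma$. So they agree to first order along $\Sigma$, and linear interpolation between them in a thin neighborhood creates no new zeros. We may thus assume that $\tau_m = j^{m-1}h$ near $\Sigma - O_1$.

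Lift $\tau_m$ to a section $\tau$ of $J^\mu$ which equals $j^\mu h$ near $\Sigma - O_1$, and is unchanged on $O_1$. Since $\iota \neq 0$, the sets $\Sigma_i$ with $i > m$ are as before. For $i < m$ the section $\tau_i$ is transverse to zero near $\Sigma$, because $\tau_m$ is. A small perturbation away from $\cN \cup \Sigma$ makes $\tau$ generic. This completes the inductive step.

At $m = 1$ we obtain a smooth function $s_1$ on $C_\R$, close to $s$ and equal to $h_0$ near $\cN$, which is holomorphic along the fibers on a neighborhood $O$ of its zero set $K$. Its $\mu$-jet does not vanish at any smooth point of a fiber in $O$, so $K$ meets each fiber in a finite set.

\subsection*{II.3} We next construct a Stein neighborhood of $K$ in $C$; for the standard facts used here see \cite[Chapters 2--3]{Fo}. Choose three smooth functions:
\begin{itemize}
\item a strictly plurisubharmonic $\rho_0 \geq 0$ on $Y$, with zero set $Y_\R$;
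\item an extension $\phi$ of $|s_1|^2$ to $C$, equal to $|h_0|^2$ near $\cN$;
\item a function $\psi$ near $K$, whose Levi form is positive on $\ker d\pi$.
\end{itemize}
To get $\psi$, patch strictly plurisubharmonic functions defined near the finite sets $K \cap C_y$, using a partition of unity on $Y$.

Let $L$ be a small compact neighborhood of $K$ in $C$, with $L \cap C_\R \subset O$. Choose $\epsilon,\delta > 0$ so that $\phi > 3\epsilon$ on $\partial L \cap C_\R$ and $|\delta\psi| < \epsilon$ on $L$, and put
$$\rho = \phi + \delta\psi + \lambda\,\rho_0 \circ \pi \;.$$
At points of $L \cap C_\R$ the Levi form of $\phi + \delta\psi$ is positive on $\ker d\pi$. So for large $\lambda$ the function $\rho$ is strictly plurisubharmonic on a neighborhood of $L \cap C_\R$, and it remains so as $\lambda$ increases. For still larger $\lambda$ the set $\Omega = \{x \in L : \rho(x) < 2\epsilon\}$ is relatively compact both in that neighborhood and in the interior of $L$. Hence $\Omega$ is Stein, and $K' = \{\rho \leq 3\epsilon/2\} \subset \Omega$ is a compact holomorphically convex neighborhood of $K$.

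Let $y \in Y_\R$. By the Oka--Weil theorem and Cartan's extension theorem, $s_1$ can be approximated on $K' \cap C_y$ by a function holomorphic on $\Omega$. The same function approximates $s_1$ on the nearby fibers of $K' \cap C_\R$. Combine finitely many of these by a partition of unity on $Y_\R$, and approximate the functions of the partition by holomorphic functions on $Y$. We obtain a holomorphic $s_2 : \Omega \to \C^c$, as close to $s_1$ on $K' \cap C_\R$ as we please. After adding a small constant, zero is a regular value of $s_2$.

Finally, extend $s_1$ continuously to $C$. Let $\chi$ be a cutoff function supported in $K'$ and equal to $1$ near $K$, and put $s' = \chi s_2 + (1-\chi)s_1$. If $s_2$ is close enough to $s_1$, all zeros of $s'$ on $C_\R$ lie in the interior of $\{\chi = 1\}$. Since $\pi$ is proper, the same is true over a neighborhood of $Y_\R$. So $s'$ has the required properties. \done

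\end{document}
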